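\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{problem}{Open Problem}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[An optimal differentiable sphere theorem]{An optimal differentiable sphere theorem for Ricci pinched submanifolds in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C40, 53E20, 53C20}
\keywords{Submanifold, differentiable sphere theorem, Ricci flow, convergence theorem, curvature pinching}

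\begin{abstract}
We prove that a closed submanifold $M^n$ $(n\geq3)$ of arbitrary codimension in a space form of curvature $c$ is diffeomorphic to a spherical space form if $\Ric>(n-2)(c+|H|^2/n^2)$. When $c\geq0$ and $n\geq4$, it is diffeomorphic to the standard sphere. This confirms a conjecture of Xu and Gu, and the bound is optimal in every even dimension. The proof rests on a new convergence theorem for the Ricci flow. Its hypothesis does not imply positive isotropic curvature, and it is sharp on $S^1\times S^{n-1}$, $S^m\times S^m$ and $\mathbb{CP}^2$. We also obtain the differentiable sphere theorem proposed by Liu, Xu, Ye and Zhao, up to a factor $2$ in the squared norm of the tracefree second fundamental form.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a closed connected submanifold immersed in the simply connected space form $\mathbb F^{n+d}(c)$ of constant curvature $c$. Denote by $A$ its second fundamental form, by $H=\tr A$ its mean curvature vector, and by $\mathring A$ the tracefree part of $A$. For $c\geq0$ and $n\geq4$, the method of Lawson and Simons \cite{LS} gives two sharp conditions that force $M$ to be homeomorphic to a sphere, whatever the codimension. The first, due to Shiohama and Xu \cite{SX}, is
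\begin{equation}\label{SX}
|\mathring A|^2+\frac{n-2}{\sqrt{n(n-1)}}\,|H||\mathring A|<nc+\frac{|H|^2}{n}.
\end{equation}
It is usually written as $|A|^2<\alpha(n,H,c)$, where
\[
\alpha(n,H,c)=nc+\frac{n|H|^2}{2(n-1)}-\frac{n-2}{2(n-1)}\sqrt{|H|^4+4(n-1)c|H|^2}.
\]
The second, due to Xu and Gu \cite{XG}, goes back to Ejiri's rigidity theorem for minimal submanifolds \cite{Ej}. It is
\begin{equation}\label{XG}
\Ric>(n-2)\Big(c+\frac{|H|^2}{n^2}\Big).
\end{equation}

Whether these conditions also exclude exotic spheres is a basic question of the subject. For $c=0$, condition \eqref{SX} was settled by Andrews and Baker \cite{AB} with the mean curvature flow, and by Xu and Gu \cite{XG10} with the Ricci flow. Liu, Xu, Ye and Zhao \cite{LXYZ} deduced differentiable sphere theorems from the mean curvature flow under integral conditions, and posed the case $c>0$ of \eqref{SX} as their Open Problem 5.1. Partial answers are due to Lei and Xu \cite{LX} and Pu \cite{Pu}; see also the survey \cite{LX2}. Recently Chow \cite{Ch} found new tensorial conditions for the mean curvature flow in Euclidean space.

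Xu and Gu \cite{XG} proved a differentiable sphere theorem under a strengthening of \eqref{XG}, and conjectured that \eqref{XG} itself suffices. Ge, Tao and Zhou \cite{GTZ} later refined the topological theory of Ricci pinched submanifolds, but to our knowledge the differentiable statement has remained open. The difficulty is that \eqref{XG} allows very negative sectional curvatures. It does not imply positive isotropic curvature pointwise (Remark \ref{notPIC}), so the convergence theorems of B\"ohm--Wilking \cite{BW}, Brendle--Schoen \cite{BS} and Brendle \cite{Br} do not apply directly. In this paper we prove the conjecture.

\begin{theorem}\label{main-Ricci}
Let $M^n$ $(n\geq3)$ be a closed submanifold of $\mathbb F^{n+d}(c)$, $c\in\R$, satisfying \eqref{XG}. Then the normalized Ricci flow starting from the induced metric converges to a metric of constant positive curvature. In particular, $M$ is diffeomorphic to a spherical space form. If $c\geq0$ and $n\geq4$, then $M$ is diffeomorphic to the standard $n$-sphere.
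\end{theorem}

The minimal Clifford product $S^m\times S^m\subset S^{2m+1}$ has $\Ric=n-2$, where $n=2m$. Hence Theorem \ref{main-Ricci} is optimal in every even dimension.

We deduce it from an intrinsic theorem. Let $S$, $Z$ and $W$ be the scalar curvature, the tracefree Ricci tensor and the Weyl operator of a metric. For a symmetric matrix $D$, let $D\wedge D$ be the operator $x\wedge y\mapsto Dx\wedge Dy$ on $\Lambda^2\R^n$. We write $|\cdot|$ for the Hilbert--Schmidt norm and define
\begin{align}
\|W\|&=\min\big\{|D|^2:\ D\geq0,\ \ -D\wedge D\leq E\leq D\wedge D\big\},\label{normW}\\
[Z]&=\max\big\{\tr(VZ):\ V=V^T,\ \tr V=0,\ |V|_{\op}\leq1,\ |V|^2\leq2\big\}.\label{normZ}
\end{align}
In \eqref{normW}, $E$ ranges over all algebraic curvature operators with Weyl part $W$. We shall see that both expressions are norms.

\begin{theorem}\label{main-flow}
Let $(M^n,g)$ $(n\geq4)$ be a closed connected Riemannian manifold such that
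\begin{equation}\label{cone}
(n-2)\|W\|+(n-1)[Z]<S
\end{equation}
at every point. Then the normalized Ricci flow starting from $g$ converges to a metric of constant positive curvature.
\end{theorem}

Equality holds in \eqref{cone} on $S^1\times S^{n-1}$, on the Einstein product $S^m\times S^m$ and on $\mathbb{CP}^2$ (Remark \ref{sharp}). Theorem \ref{main-flow} is in the spirit of the pinching theorems of Huisken \cite{Hu}, Margerin \cite{Ma} and Nishikawa \cite{Ni}, which measure $W$ and $Z$ in the Hilbert--Schmidt norm. The new ingredient is the norm \eqref{normW}. The Gauss equation gives $\|W\|\leq|\mathring A|^2$ in every codimension. Moreover, $\|W\|$ satisfies a sharp differential inequality along Hamilton's ODE (Proposition \ref{Weyl}).

For submanifolds we obtain the following statement, which contains Theorem \ref{main-Ricci} for $n\geq4$. Its hypothesis differs from \eqref{SX} only in the second term.

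\begin{theorem}\label{main-sub}
Let $M^n$ $(n\geq4)$ be a closed submanifold of $\mathbb F^{n+d}(c)$, $c\in\R$. If
\begin{equation}\label{extr}
|\mathring A|^2+[Z]<nc+\frac{|H|^2}{n},
\end{equation}
then the conclusions of Theorem \ref{main-Ricci} hold.
\end{theorem}

\begin{coro}\label{half}
Let $M^n$ $(n\geq4)$ be a closed submanifold of $\mathbb F^{n+d}(c)$ with $c>0$. If
\[
|\mathring A|^2<\frac12\Big(\alpha(n,H,c)-\frac{|H|^2}{n}\Big),
\]
then $M$ is diffeomorphic to the standard $n$-sphere.
\end{coro}

Without the factor $\frac12$, the hypothesis would be \eqref{SX}. At a zero of $H$, Corollary \ref{half} allows $|A|^2<nc/2$, whereas the bounds in \cite{LX,Pu} are of order $\sqrt n\,c$. We do not remove this factor, and we do not prove convergence of the mean curvature flow. Thus Open Problem 5.1 of \cite{LXYZ} is answered only in part.

Section 2 fixes notation and recalls the convergence criterion of B\"ohm and Wilking. Section 3 collects the properties of the two norms. We prove Theorem \ref{main-flow} in Section 4 and the sphere theorems in Section 5. Section 6 lists some remaining questions.

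\section{Preliminaries}

From now on $n\geq4$ unless stated otherwise. For real $n\times n$ matrices we put $\langle X,Y\rangle=\tr(X^TY)$, and we denote the tracefree part of $X$ by $\mathring X$ or $X^\circ$. We identify $\Lambda^2\R^n$ with the skew matrices, with inner product $(v,w)=\frac12\langle v,w\rangle$. For operators on $\Lambda^2\R^n$, the symbols $\langle\cdot,\cdot\rangle$ and $|\cdot|$ again refer to the Hilbert--Schmidt product. For arbitrary matrices $X,Y$, define
\[
(X\wedge Y)v=\tfrac12(XvY^T+YvX^T).
\]
The adjoint of $X\wedge Y$ is $X^T\wedge Y^T$, and
\begin{equation}\label{wedge}
\begin{split}
(X\wedge Y)(X'\wedge Y')&=\tfrac12(XX'\wedge YY'+XY'\wedge YX'),\\
\tr(X\wedge Y)&=\tfrac12\big(\tr X\tr Y-\tr(XY)\big).
\end{split}
\end{equation}

An algebraic curvature operator is a symmetric operator $R$ on $\Lambda^2\R^n$ satisfying the first Bianchi identity. We write $R_{ijkl}=(R(e_i\wedge e_j),e_k\wedge e_l)$ and $\Ric(R)_{ik}=\sum_jR_{ijkj}$, so that the unit sphere corresponds to $I=\id\wedge\id$. There is an orthogonal decomposition
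\[
R=\frac{S}{n(n-1)}I+\frac{2}{n-2}Z\wedge\id+W.
\]
We write $R\equiv R'$ if $R$ and $R'$ have the same Weyl part. If $X$ and $Y$ are symmetric, then $X\wedge Y$ is an algebraic curvature operator and $X\wedge Y\equiv\mathring X\wedge\mathring Y$. Also $\Ric(X\wedge X)=(\tr X)X-X^2$.

Along the Ricci flow, the curvature operator satisfies $\partial_tR=\Delta R+2Q(R)$ in a moving frame \cite{Ha86}. Here $Q(R)=R^2+R^\#$ is an algebraic curvature operator, and
\begin{equation}\label{sharpdef}
(R^\#v,v)=-\tfrac12\tr(\ad_vR\ad_vR),\qquad \ad_vw=vw-wv.
\end{equation}
We need the following standard formulas for the components of $Q(R)$; see \cite{Hu} and \cite[Section 2]{BW}. With $W(Z)_{ik}=\sum_{j,l}W_{ijkl}Z_{jl}$, they read
\begin{align}
S(Q(R))&=\frac{S^2}{n}+|Z|^2,\label{QS}\\
Z(Q(R))&=W(Z)+\frac{(n-2)S}{n(n-1)}Z-\frac{2}{n-2}(Z^2)^\circ,\label{QZ}\\
Q(R)&\equiv Q(W)+\frac{1}{n-2}Z\wedge Z.\label{QW}
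\end{align}

\begin{theorem}[{\cite[Theorem 5.1]{BW}}]\label{BW}
Let $C(s)$, $s\in[0,1)$, be a continuous family of closed convex $O(n)$-invariant cones of full dimension in the space of algebraic curvature operators. Suppose that
\begin{enumerate}
\item[(i)] every nonzero $R\in C(s)$ has positive scalar curvature;
\item[(ii)] for $s\in(0,1)$ and nonzero $R\in C(s)$, the operator $Q(R)$ lies in the interior of the tangent cone of $C(s)$ at $R$;
\item[(iii)] $C(s)$ converges to the ray $\R_+I$ in the pointed Hausdorff topology as $s\to1$.
\end{enumerate}
If the curvature operator of a closed manifold lies in the interior of $C(0)$ at every point, then the normalized Ricci flow converges to a metric of constant positive curvature.
\end{theorem}

For a convex function $\varphi$, we denote by $\varphi'(R;X)$ its one-sided derivative at $R$ in the direction $X$. It is sublinear and continuous in $X$. If $\varphi$ is a seminorm, then $\varphi'(R;X)\leq\varphi(X)$.

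\section{Two norms on curvature operators}

We call $(E,D)$ an \emph{admissible pair} for $R$ if $E$ is an algebraic curvature operator with $E\equiv R$, if $D$ is symmetric and nonnegative, and if $\pm E\leq D\wedge D$. We write $\|R\|=\|W\|$ for the minimum of $|D|^2$ over such pairs. It is attained by compactness. To an admissible pair we attach
\begin{equation}\label{defN}
a=|D|^2,\qquad N=\Ric(E)+D^2,\qquad \nu=\tfrac1n\tr N.
\end{equation}

The first lemma is a case of Lieb's concavity theorem \cite{Li}. We include a short proof.

\begin{lemma}\label{Lieb}
Let $A_1,\dots,A_k$ be symmetric and let $D=(\sum A_\beta^2)^{1/2}$. Then
\[
\pm\sum A_\beta\wedge A_\beta\leq D\wedge D.
\]
\end{lemma}

\begin{proof}
By approximation, it suffices to treat any $D>0$ with $D^2\geq\sum A_\beta^2$. The operator $\Psi=(D\wedge D)^{-1}\sum A_\beta\wedge A_\beta$ is given by $\Psi v=\sum D^{-1}A_\beta vA_\beta D^{-1}$. For unit vectors $\xi,\eta$ we have
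\[
|\xi^T(\Psi v)\eta|\leq|v|_{\op}\sum|A_\beta D^{-1}\xi||A_\beta D^{-1}\eta|\leq|v|_{\op}.
\]
So the eigenvalues of $\Psi$ have modulus at most $1$. The symmetric operator
\[
(D\wedge D)^{-1/2}\Big(\sum A_\beta\wedge A_\beta\Big)(D\wedge D)^{-1/2}
\]
is conjugate to $\Psi$, and the lemma follows.
\end{proof}

\begin{lemma}\label{seminorm}
The function $\|\cdot\|$ is an $O(n)$-invariant seminorm. For symmetric $X,Y$ we have
\begin{equation}\label{product}
\|X\wedge Y\|\leq|\mathring X||\mathring Y|.
\end{equation}
Every admissible pair for $R$ satisfies
\begin{equation}\label{HS}
2|W|^2\leq\frac{n-1}{n}a^2,\qquad 2|W|^2\leq\frac{n-2}{n-1}\Big(a+\frac{|\nu|}{n-2}\Big)^2.
\end{equation}
In particular, $\|\cdot\|$ is a norm on Weyl operators.
\end{lemma}

\begin{proof}
Invariance and homogeneity are clear. If $(E_i,D_i)$ is admissible for $R_i$, then $(E_1+E_2,(D_1^2+D_2^2)^{1/2})$ is admissible for $R_1+R_2$ by Lemma \ref{Lieb}. This gives the triangle inequality. The same lemma gives $\|X\wedge X\|\leq|\mathring X|^2$. Now write
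\[
4X\wedge Y=(tX+t^{-1}Y)\wedge(tX+t^{-1}Y)-(tX-t^{-1}Y)\wedge(tX-t^{-1}Y)
\]
and optimize in $t$ to get \eqref{product}.

The product of the nonnegative operators $D\wedge D\pm E$ has nonnegative trace. Hence
\[
2|E|^2\leq2|D\wedge D|^2=a^2-|D^2|^2\leq\frac{n-1}{n}a^2.
\]
The scalar curvature of $E$ is $n\nu-a$. Subtracting the scalar component, we obtain
\[
2|W|^2\leq\frac{n-1}{n}a^2-\frac{(n\nu-a)^2}{n(n-1)}\leq\frac{n-2}{n-1}a^2+\frac{2a\nu}{n-1}.
\]
Both inequalities in \eqref{HS} follow.
\end{proof}

We turn to the norm \eqref{normZ}. For a unit vector $e$, put $\pi_e=ee^T-\frac1n\id$.

\begin{lemma}\label{bracket}
Let $Z$ be symmetric and tracefree.
\begin{enumerate}
\item[(i)] We have $\frac{n}{n-1}|Z|_{\op}\leq\sqrt{\frac{n}{n-1}}\,|Z|\leq[Z]\leq\sqrt2\,|Z|$.
\item[(ii)] If $P\geq0$, then $[\mathring P]\leq\tr P$. The inequality is strict if $P>0$.
\item[(iii)] Let $V$ be any maximizer in \eqref{normZ}. Then there are $\sigma,p\geq0$, a sign $\epsilon$ and a unit vector $e$ such that
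\[
Z=\sigma V+\epsilon p\,\pi_e.
\]
Moreover, $|V|^2=2$ if $\sigma>0$, and $Ve=\epsilon e$ if $p>0$. In particular, $[Z]=2\sigma+p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality in (i) holds for all tracefree symmetric matrices. It shows that $\sqrt{n/(n-1)}\,Z/|Z|$ is a competitor in \eqref{normZ}, which gives the second. The third is the Cauchy--Schwarz inequality.

For (ii), note that $\tr(V\mathring P)=\tr(VP)\leq\tr P$. If $P>0$, apply this to $P-\lambda_{\min}(P)\id$.

For (iii), the origin is interior to both convex constraints in \eqref{normZ}. The Lagrange multiplier rule therefore gives $Z=\sigma V+(P_+-P_-)^\circ$. Here $\sigma\geq0$ vanishes unless $|V|^2=2$, and $P_\pm\geq0$ is supported on the $(\pm1)$-eigenspace of $V$. If at most one eigenvalue of $V$, counted with multiplicity, has modulus $1$, we are done. Otherwise $|V|^2\leq2$ and $\tr V=0$ force $V=\pi_e-\pi_{e'}$ with $e\perp e'$. Then $(P_+-P_-)^\circ=p_+\pi_e-p_-\pi_{e'}$, and we absorb $\min\{p_+,p_-\}V$ into $\sigma V$.
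\end{proof}

The last lemma of this section shows that $\|Z\wedge Z\|$ is small when $Z$ is close to the tracefree Ricci tensor of a cylinder.

\begin{lemma}\label{ZZ}
Let $Z=Z_1+Z_2$, where $Z_1$ is a multiple of $\pi_e$, and $Z_2$ is symmetric, tracefree and orthogonal to $Z_1$. If $|Z_1|\geq|Z_2|$, then $\|Z\wedge Z\|\leq2|Z_1||Z_2|$.
\end{lemma}

\begin{proof}
We have $Z_1\wedge Z_1\equiv0$, because $ee^T\wedge ee^T=0$. So we may assume $Z_2\neq0$. Put $t^2=|Z_1|/|Z_2|\geq1$ and $B_\pm=t^{-1}Z_1\pm tZ_2$. Then $|B_\pm|^2=2|Z_1||Z_2|$ and
\[
Z\wedge Z\equiv\frac{1+t^{-2}}{2}B_+\wedge B_+-\frac{1-t^{-2}}{2}B_-\wedge B_-.
\]
The claim follows from \eqref{product}.
\end{proof}

\section{The convergence of Ricci flow}

For an algebraic curvature operator $R$, put
\[
x=(n-2)\|W\|,\qquad y=(n-1)[Z].
\]
We denote by $x'$, $y'$ and $S'$ the one-sided derivatives of $x$, $y$ and $S$ at $R$ in the direction $Q(R)$. We shall estimate $x'$ and $y'$ in turn. The main step is the following lemma.

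\begin{lemma}\label{key}
Let $2\leq k\leq n$. Let $E$ be an algebraic curvature operator on $\R^k$, and let $D>0$ satisfy $\pm E\leq D\wedge D$. Put $N=\Ric(E)+D^2$ and
\[
\dot D=\frac12|D|^2D-D^3-\frac{ND^{-1}N}{2(n-2)}.
\]
If $Ev=\epsilon(D\wedge D)v$ for some $v\in\Lambda^2\R^k$ and $\epsilon=\pm1$, then
\begin{equation}\label{keyineq}
\epsilon\Big(\Big(E^\#-\frac{N\wedge N}{n-2}\Big)v,v\Big)\leq2\big((\dot D\wedge D)v,v\big).
\end{equation}
\end{lemma}

\begin{proof}
We split the proof into three steps.

\textbf{Step 1.} We first normalize $E$. Put
\[
J=D^{1/2}\wedge D^{1/2},\qquad F=J^{-1}EJ^{-1},\qquad u=Jv=D^{1/2}vD^{1/2}.
\]
Then $F$ is an algebraic curvature operator with $|F|_{\op}\leq1$ and $Fu=\epsilon u$. For a symmetric matrix $Y$, write $\tilde Y=D^{-1/2}YD^{-1/2}$. For symmetric $Y_1,Y_2$ we then have
\begin{equation}\label{tilde}
((Y_1\wedge Y_2)v,v)=\tfrac12\langle\tilde Y_1u,u\tilde Y_2\rangle.
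\end{equation}

The operator $T=J\ad_vJ$ is skew. It is given by $Tw=uwD-Dwu$, that is, $T=2u\wedge D$. By \eqref{sharpdef}, $(E^\#v,v)=\frac12\langle FT,TF\rangle$. Since $|FT|\leq|T|$ and $|TF|\leq|T|$, it follows that
\begin{equation}\label{step1}
\epsilon(E^\#v,v)\leq\tfrac12|T|^2-\tfrac14|FT-\epsilon TF|^2.
\end{equation}
By \eqref{wedge} and \eqref{tilde},
\begin{equation}\label{T2}
\tfrac12|T|^2=\tfrac12|D|^2|u|^2-|Du|^2=\big(((|D|^2D-2D^3)\wedge D)v,v\big).
\end{equation}

\textbf{Step 2.} Next we pair $FT-\epsilon TF$ with the operators $L_B=2B\wedge\id$, where $B$ is an arbitrary $k\times k$ matrix. For all matrices $X,Y$ we have
\[
2\tr\big(F(X\wedge Y)\big)=\sum F_{ijlm}X_{il}Y_{jm}.
\]
Put $\rho=D^{-1/2}\Ric(E)D^{-1/2}$. Then $\sum_{j,m}F_{ijlm}D_{jm}=\rho_{il}$, as one sees in an eigenbasis of $D$. The Bianchi identity gives
\[
\sum_{i,l}F_{ijlm}u_{il}=\tfrac12\sum_{i,l}F_{iljm}u_{il}=(Fu)_{jm}.
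\]
Therefore
\[
2\tr\big(F(X\wedge D)\big)=\langle X,\rho\rangle,\qquad 2\tr\big(F(u\wedge Y)\big)=\epsilon\langle u,Y\rangle.
\]
By \eqref{wedge}, $TL_{B^T}=2(uB^T)\wedge D+2u\wedge(DB^T)$. Hence
\[
\langle FT,L_B\rangle=\tr(FTL_{B^T})=\langle uB^T,\rho\rangle+\epsilon\langle u,DB^T\rangle=\langle B,\rho u-\epsilon uD\rangle.
\]
Taking adjoints gives
\[
\langle TF,L_B\rangle=-\langle FT,L_{B^T}\rangle=\langle B,u\rho-\epsilon Du\rangle.
\]
Since $\tilde N=\rho+D$, we conclude that
\begin{equation}\label{step2}
\langle FT-\epsilon TF,L_B\rangle=\langle B,\tilde Nu-\epsilon u\tilde N\rangle.
\end{equation}

\textbf{Step 3.} Choose $B=\tilde Nu-\epsilon u\tilde N$. This matrix is tracefree, so \eqref{wedge} gives
\[
|L_B|^2=(k-2)|B|^2\leq(n-2)|B|^2.
\]
By \eqref{step2} and the Cauchy--Schwarz inequality, $|FT-\epsilon TF|^2\geq|B|^2/(n-2)$. On the other hand, \eqref{tilde} shows that
\[
\tfrac14|B|^2=\tfrac12|\tilde Nu|^2-\tfrac{\epsilon}{2}\langle\tilde Nu,u\tilde N\rangle
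=\big((ND^{-1}N\wedge D)v,v\big)-\epsilon\big((N\wedge N)v,v\big).
\]
Inserting these facts and \eqref{T2} into \eqref{step1} yields \eqref{keyineq}.
\end{proof}

\begin{prop}\label{Weyl}
Let $(E,D)$ be an admissible pair for $R$ with $|D|^2=\|W\|$, and let $\nu$ be as in \eqref{defN}. Then
\begin{equation}\label{xprime}
x'\leq\frac{x^2}{n}-n\nu^2+\|Z\wedge Z\|.
\end{equation}
\end{prop}

\begin{proof}
If $W=0$, then $D=0$ and $E=0$, and the claim follows from \eqref{QW}. So assume $W\neq0$. Put $G=D^2$ and
\[
X=Q(E)-G\wedge G-\frac{N\wedge N}{n-2}.
\]
Apply \eqref{QW} to both $R$ and $E$, and use $\Ric(E)=N-G$. This gives
\begin{equation}\label{split}
Q(R)\equiv X+\frac{\big((n-3)G+2N\big)\wedge G}{n-2}+\frac{Z\wedge Z}{n-2}.
\end{equation}

We first estimate the derivative of $\|\cdot\|$ in the direction $X$. Let $U$ be the range of $D$. Since $\pm E\leq D\wedge D$, the operator $E$ is supported on $\Lambda^2U$, and $\dim U\geq2$. Hence $N$ is supported on $U$ and $X$ is supported on $\Lambda^2U$. Moreover, $E^\#$ may be computed in $\Lambda^2U$. So we can work on $U$, where $D>0$, and define $\dot D$ as in Lemma \ref{key}.

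Let $v\in\Lambda^2U$ lie in the kernel of $D\wedge D-\epsilon E$. Then $(E^2v,v)=((G\wedge G)v,v)$, and Lemma \ref{key} gives
\[
\epsilon(Xv,v)\leq2((\dot D\wedge D)v,v).
\]
Fix $\delta>0$ and put $D_t=D+t(\dot D+\delta D)$. The operator $D_t\wedge D_t-\epsilon(E+tX)$ on $\Lambda^2U$ is nonnegative at $t=0$. Its derivative at $t=0$ is positive definite on its kernel. It is therefore nonnegative for small $t>0$, for both signs $\epsilon$. Thus $(E+tX,D_t)$ is admissible for $R+tX$. Letting $\delta\to0$, we see that the derivative of $\|\cdot\|$ at $R$ in the direction $X$ is at most
\[
2\langle D,\dot D\rangle=a^2-2|G|^2-\frac{\tr(DND^{-1}N)}{n-2}\leq a^2-2|G|^2-\frac{|N|^2}{n-2}.
\]
In the last step we used $\sum N_{ij}^2\,d_i/d_j\geq\sum N_{ij}^2$, where the $d_i$ are the eigenvalues of $D$ on $U$.

Now return to $\R^n$, where $|G|^2=|\mathring G|^2+a^2/n$ and $|N|^2=|\mathring N|^2+n\nu^2$. By \eqref{split}, sublinearity and \eqref{product},
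\begin{align*}
x'&\leq(n-2)(a^2-2|G|^2)-|N|^2+(n-3)|\mathring G|^2+2|\mathring N||\mathring G|+\|Z\wedge Z\|\\
&=\frac{(n-2)^2a^2}{n}-n\nu^2-(n-2)|\mathring G|^2-\big(|\mathring N|-|\mathring G|\big)^2+\|Z\wedge Z\|.
\end{align*}
Since $x=(n-2)a$, this proves \eqref{xprime}.
\end{proof}

The next lemma controls the terms that are quadratic in $Z$.

\begin{lemma}\label{quadratic}
Let $Z\neq0$, and let $V,\sigma,p,\epsilon,e$ be as in Lemma \ref{bracket}(iii). Then
\begin{equation}\label{quad}
\|Z\wedge Z\|-\frac{2(n-1)}{n-2}\tr(VZ^2)+\frac{\sigma^2}{n}\leq|Z|^2+\frac{n-1}{n}[Z]^2.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Case 1: $p=0$.} Here $Z=\sigma V$, $|V|^2=2$ and $[Z]=2\sigma$. Since $\|Z\wedge Z\|\leq|Z|^2$, it suffices to show that
\begin{equation}\label{cubic}
-\tr V^3\leq\frac{2(n-2)}{n}-\frac{1}{2n}.
\end{equation}
Let $-1\leq v_1\leq\dots\leq v_n$ be the eigenvalues of $V$. If $v_2<0$, then $\tr V=0$ gives $2=|V|^2\geq\frac{2n}{n-2}v_2^2$. So in any case $1+v_2\geq1/n$. Since $v_1\in[-1,0]$, we also have
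\[
\sum_{i\geq2}\Big(v_i-\frac2n\Big)^2\geq2+\frac4n-\Big(1+\frac2n\Big)^2=1-\frac{4}{n^2}\geq\frac12.
\]
Therefore
\[
\tr V^3+2-\frac4n=\sum_i(1+v_i)\Big(v_i-\frac2n\Big)^2\geq\frac{1}{2n},
\]
which is \eqref{cubic}.

\textbf{Case 2: $p>0$.} Put
\[
m=\frac{n}{n-1},\qquad b^2=2-m=\frac{n-2}{n-1},\qquad \Pi=m\pi_e,\qquad q=\sigma+\frac pm\geq\sigma.
\]
Then $V=\epsilon\Pi+V'$ and $Z=\epsilon q\Pi+\sigma V'$, where $V'$ is tracefree and $V'e=0$. We have $|\Pi|^2=m$ and $|V'|\leq b$, with equality if $\sigma>0$. Hence
\[
|Z|^2=mq^2+b^2\sigma^2,\qquad [Z]=mq+b^2\sigma.
\]
Since $\sqrt m\,q\geq b\sigma$ and $\sqrt m\,b<1$, Lemma \ref{ZZ} gives $\|Z\wedge Z\|\leq2q\sigma$.

Next, $\tr\Pi^3=mb^2$, $\tr(\Pi^2V')=0$ and $\tr(\Pi V'^2)=-|V'|^2/(n-1)$. Thus
\[
-\frac{2}{b^2}\tr(VZ^2)=-\epsilon\Big(2mq^2-\frac{2(\sigma^2+2q\sigma)}{n-1}\Big)-\frac{2\sigma^2}{b^2}\tr V'^3.
\]
The expression in parentheses is nonnegative because $q\geq\sigma$. Also $|\tr V'^3|\leq b^3$. So the left side of \eqref{quad} minus its right side is at most
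\begin{align*}
&2q\sigma+2mq^2-\frac{2(\sigma^2+2q\sigma)}{n-1}+2b\sigma^2+\frac{\sigma^2}{n}-mq^2-b^2\sigma^2-\frac{(mq+b^2\sigma)^2}{m}\\
&\qquad=-\frac{2q\sigma}{n-1}+\Big(2b-b^2-\frac{(n-2)^2}{n(n-1)}-\frac{2}{n-1}+\frac1n\Big)\sigma^2\\
&\qquad\leq-\frac{2q\sigma}{n-1}+\frac{2n-5}{n(n-1)}\sigma^2\leq0.
\end{align*}
Here we used $2b-b^2\leq1$ and $q\geq\sigma$.
\end{proof}

\begin{prop}\label{total}
Every algebraic curvature operator satisfies
\begin{equation}\label{uprime}
x'+y'\leq\frac{(x+y)^2}{n}+\frac{n-2}{n(n-1)}(S-x-y)\,y+|Z|^2.
\end{equation}
\end{prop}

\begin{proof}
If $Z=0$, then $y'=0$ by \eqref{QZ}, and \eqref{uprime} follows from \eqref{xprime}. So assume $Z\neq0$. By the rule for differentiating a maximum, there is a maximizer $V$ in \eqref{normZ} with $y'=(n-1)\langle V,Z(Q(R))\rangle$. By \eqref{QZ},
\begin{equation}\label{yprime}
y'=(n-1)\langle V,W(Z)\rangle+\frac{(n-2)Sy}{n(n-1)}-\frac{2(n-1)}{n-2}\tr(VZ^2).
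\end{equation}
Write $Z=\sigma V+\epsilon p\,\pi_e$ as in Lemma \ref{bracket}, and let $a,\nu$ belong to the pair used in Proposition \ref{Weyl}.

The pair $(V\wedge V,(V^2)^{1/2})$ is admissible for $V\wedge V$ and has $N=0$. We apply the second inequality of \eqref{HS} both to this pair and to $(E,D)$. Since $|V|^2\leq2$, we obtain
\[
\langle V,W(V)\rangle=2\langle W,V\wedge V\rangle\leq\frac{n-2}{n-1}\Big(a+\frac{|\nu|}{n-2}\Big)|V|^2\leq\frac{2(x+|\nu|)}{n-1}.
\]

If $p>0$, diagonalize $V$ in a basis with $e_1=e$, and let $V'$ be as in Case 2 above. Since $\sum_jW_{1j1j}=0$, the first inequality of \eqref{HS} gives
\[
|\langle V,W(\pi_e)\rangle|=\Big|\sum_{j\geq2}W_{1j1j}V'_{jj}\Big|\leq|W||V'|\leq\sqrt{\frac{n-2}{2n}}\,a\leq\frac{x}{n-1}.
\]
As $[Z]=2\sigma+p$, these two estimates yield
\[
(n-1)\langle V,W(Z)\rangle\leq x[Z]+2\sigma|\nu|\leq\frac{xy}{n-1}+n\nu^2+\frac{\sigma^2}{n}.
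\]
Now add \eqref{xprime} and \eqref{yprime}. The terms $n\nu^2$ cancel, and Lemma \ref{quadratic} gives
\[
x'+y'\leq\frac{x^2}{n}+\frac{xy}{n-1}+\frac{y^2}{n(n-1)}+\frac{(n-2)Sy}{n(n-1)}+|Z|^2.
\]
The right side equals that of \eqref{uprime}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-flow}]
For $0<\lambda<1$, let
\[
\mathcal C_\lambda=\{R:\ x+y\leq\lambda S\}.
\]
By Lemmas \ref{seminorm} and \ref{bracket}, $x+y$ is an $O(n)$-invariant norm on the space of pairs $(Z,W)$. Hence the $\mathcal C_\lambda$ form a continuous family of closed convex $O(n)$-invariant cones of full dimension. Their nonzero elements have $S>0$, and $\mathcal C_\lambda\to\R_+I$ as $\lambda\to0$.

Let $R\neq0$ be a boundary point of $\mathcal C_\lambda$, so that $x+y=\lambda S$. By \eqref{QS} and \eqref{uprime},
\[
x'+y'-\lambda S'\leq-(1-\lambda)\Big(\frac{\lambda S^2}{n}-\frac{(n-2)Sy}{n(n-1)}-|Z|^2\Big).
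\]
We have $y\leq\lambda S$, and $|Z|^2\leq y^2/(n(n-1))$ by Lemma \ref{bracket}(i). Therefore
\[
x'+y'-\lambda S'\leq-\frac{\lambda(1-\lambda)^2}{n(n-1)}S^2<0.
\]
The convex function $x+y-\lambda S$ thus has negative derivative at $R$ in all directions close to $Q(R)$. So $Q(R)$ lies in the interior of the tangent cone of $\mathcal C_\lambda$ at $R$.

Since $M$ is compact, \eqref{cone} places its curvature operators in the interior of $\mathcal C_{\lambda_0}$ for some $\lambda_0<1$. Theorem \ref{BW}, applied to $C(s)=\mathcal C_{(1-s)\lambda_0}$, completes the proof.
\end{proof}

\begin{remark}\label{sharp}
Consider the following three homogeneous spaces.

(i) On $S^1\times S^{n-1}$ we have $W=0$, $Z=-(n-2)\pi_e$ with $[\pi_e]\leq1$, and $S=(n-1)(n-2)$.

(ii) On the minimal Clifford product $S^m\times S^m$ we have $R=I+B\wedge B$, where $B^2=\id$ and $\tr B=0$. So $Z=0$, $\|W\|\leq n$ and $S=n(n-2)$.

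(iii) On $\mathbb{CP}^2$ with $S=24$, we have $Z=0$, and $W$ has eigenvalues $4,-2,-2,0,0,0$. The pair $(W-I,\sqrt3\id)$ shows that $\|W\|\leq12$.

In each case $x+y\leq S$. None of these manifolds is a spherical space form, so equality holds by Theorem \ref{main-flow}. Hence the coefficient $n-1$ in \eqref{cone} cannot be lowered. For even $n$, neither can the coefficient $n-2$.
\end{remark}

\section{The differentiable sphere theorems}

Let $M^n\subset\mathbb F^{n+d}(c)$, and let $A_1,\dots,A_d$ be the shape operators for an orthonormal normal frame. Put $\kappa=c+|H|^2/n^2$. The Gauss equation reads $R=cI+\sum A_\beta\wedge A_\beta$. Together with \eqref{product}, it gives
\begin{gather}
\|W\|\leq|\mathring A|^2,\qquad S=n(n-1)\kappa-|\mathring A|^2,\label{Gauss1}\\
Z=\frac{n-2}{n}\sum(\tr A_\beta)\mathring A_\beta-\Big(\sum\mathring A_\beta^2\Big)^\circ.\label{Gauss2}
\end{gather}

\begin{proof}[Proof of Theorem \ref{main-sub}]
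By \eqref{Gauss1}, condition \eqref{extr} is equivalent to
\begin{equation}\label{extr2}
(n-2)|\mathring A|^2+(n-1)[Z]<S,
\end{equation}
and this implies \eqref{cone}. By Theorem \ref{main-flow}, the normalized Ricci flow converges to a metric of constant positive curvature.

It remains to show that $M$ is simply connected when $c\geq0$. We use the averaging argument of Lawson and Simons \cite{LS}. By Lemma \ref{bracket}(i) and \eqref{extr2},
\begin{equation}\label{Riclow}
\Ric\geq\frac Sn-\frac{n-1}{n}[Z]>\frac{n-2}{n}|\mathring A|^2\geq\frac12|\mathring A|^2.
\end{equation}
Regard $M$ as immersed in a Euclidean space, using the standard embedding of the sphere if $c>0$. This does not change $\mathring A$.

Suppose that $\pi_1(M)\neq0$. Let $\gamma$ be a shortest closed geodesic in a nontrivial free homotopy class, with unit tangent $e_1$. At each point of $\gamma$, extend $e_1$ to an orthonormal tangent frame $e_1,\dots,e_n$. We sum the second variation of length over the tangential parts of an orthonormal basis of constant vector fields. This gives
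\[
0\leq\int_\gamma\Big(\sum_{j\geq2}|A(e_1,e_j)|^2-\Ric(e_1,e_1)\Big)\leq\int_\gamma\Big(\frac12|\mathring A|^2-\Ric(e_1,e_1)\Big),
\]
which contradicts \eqref{Riclow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-Ricci}]
By assumption, $P=\Ric-(n-2)\kappa\id$ is positive definite. By \eqref{Gauss1}, its trace is $n\kappa-|\mathring A|^2$. In particular, $\kappa>0$ and $\Ric>0$. These statements also hold for $n=3$, and in that dimension the result follows from Hamilton's theorem on three-manifolds of positive Ricci curvature \cite{Ha82}.

For $n\geq4$, Lemma \ref{bracket}(ii) gives
\[
[Z]=[\mathring P]<\tr P=n\kappa-|\mathring A|^2.
\]
This is \eqref{extr}, so Theorem \ref{main-sub} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{half}]
By \eqref{Gauss2} and Lemma \ref{bracket},
\[
[Z]\leq\sqrt2\,\frac{n-2}{n}|H||\mathring A|+|\mathring A|^2.
\]
With $t=\sqrt2\,|\mathring A|$, we therefore have
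\[
|\mathring A|^2+[Z]\leq t^2+\frac{n-2}{\sqrt{n(n-1)}}|H|\,t.
\]
The right side is increasing in $t\geq0$, and it equals $n\kappa$ when $t^2=\alpha(n,H,c)-|H|^2/n$. So the hypothesis implies \eqref{extr}.
\end{proof}

\begin{remark}\label{notPIC}
Let $c=0$ and $d=2$, and suppose that at some point
\[
A_1=\diag\Big(\frac43,\frac43,1-\tau,\dots,1-\tau\Big),\qquad A_2=\sqrt{\frac{n-2}{3}}\diag(1,-1,0,\dots,0),
\]
where $\tau=\frac{2}{3(n-2)}$. Then $\kappa=1$, and the Ricci eigenvalues are $n-\frac{10}{9}$ and $n-\frac53-\tau^2$. So \eqref{XG} holds at this point. However, $R_{1212}=\frac{16}{9}-\frac{n-2}{3}$, and the frame $(e_1,e_3,e_2,e_4)$ has isotropic curvature
\[
R_{1212}+R_{1414}+R_{3232}+R_{3434}<\frac{49}{9}-\frac{n-2}{3}.
\]
This is negative for $n\geq19$.
\end{remark}

\section{Open Problems}

The first question is what remains of the differentiable part of \cite[Open Problem 5.1]{LXYZ}. Some support for it comes from Ge, Jia and Li \cite{GJL}. They proved that a closed minimal submanifold of the unit sphere with $n\geq3$ and $|A|^2<n$ is totally geodesic.

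\begin{problem}
Can the factor $\frac12$ in Corollary \ref{half} be removed?
\end{problem}

Our argument deforms the metric rather than the immersion. It therefore leaves the extrinsic counterpart of Theorem \ref{main-Ricci} untouched.

\begin{problem}
Let $M^n\subset\mathbb F^{n+d}(c)$ satisfy \eqref{XG}, with $c\geq0$ and $n\geq4$. Does the mean curvature flow converge to a round point or to a totally geodesic sphere?
\end{problem}

In odd dimensions the product $S^m\times S^m$ is not available, and the topological theorem is known under a slightly weaker Ricci bound \cite{GTZ}.

\begin{problem}
What is the optimal lower bound for the Ricci curvature in Theorem \ref{main-Ricci} when $n$ is odd?
\end{problem}

\end{document}
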